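\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fib}{fib}

\begin{document}
\title{On the order of vanishing of the modular elements of Mazur and Tate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use Bockstein homomorphisms in tamely ramified directions to show that Kato's zeta elements for an elliptic curve over $\Q$ lie in the expected determinant lattices, with no `large image' hypothesis. We then prove the order of vanishing predicted by the refined conjecture of Mazur and Tate, for every curve and every level.
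\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$, with newform $f=\sum a_nq^n$ and N\'eron differential $\omega$, and set $\Omega:=\int_{E(\mathbb R)}|\omega|$. For a root of unity $\zeta=e^{2\pi it}$ we put $\lambda(\zeta):=2\pi\int_0^\infty f(t+iy)\,dy$. This is the value at $s=1$ of $\sum a_n\zeta^nn^{-s}$. In \cite{MT} Mazur and Tate introduced the `modular elements'
\[ \theta_M:=\Omega^{-1}\sum_{a\in(\Z/M)^\times}\lambda(e^{2\pi ia/M})\,\sigma_a\in\Q[G_M],\qquad G_M:=(\Z/M)^\times/\{\pm1\}, \]
and formulated a conjecture of Birch and Swinnerton-Dyer type for them \cite[Conj.\ 4]{MT}. It is stated over subrings of $\Q$ in which the order of $E(\Q)_{\rm tors}$ is invertible, and it predicts both a lower bound for the order of vanishing of $\theta_M$ and a formula for the leading term. Our aim is to prove the first prediction in full.

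\begin{thm}\label{main}
Let $r$ be the rank of $E(\Q)$ and $s(M)$ the number of primes dividing $M$ at which $E$ has split multiplicative reduction. Let $\mathcal R$ be a subring of $\Q$ which contains $|E(\Q)_{\rm tors}|^{-1}$ and the coefficients of $\theta_M$, and let $I$ be the augmentation ideal of $\mathcal R[G_M]$. Then $\theta_M\in I^{r+s(M)}$.
\end{thm}

The assertion can be studied one prime $p$ at a time, and there has been substantial progress at primes which are suitably general for $E$.

Ota \cite{Ota} used derivatives of Kato's Euler system to prove that $\theta_M\in I^r$ for curves without complex multiplication, after restricting the level and inverting a set of primes which includes the small, the bad and the anomalous ones. The contribution of the split multiplicative primes alone was studied by Bergunde and Gehrmann \cite{BG}. Burns, Kurihara and Sano \cite{BKS} then related the conjecture to the position of Kato's elements in the determinant of Galois cohomology. The strongest result known to us is that of Bullach and Honnor \cite{BH}, who follow this route. They obtain the predicted vanishing, as well as finer statements, at primes $p>3$ at which the image of Galois is large (in some cases under a further hypothesis).

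These results leave open the primes $2$ and $3$, the primes at which $E[p]$ is reducible or has small image, and curves with complex multiplication. The main obstacle is that Kolyvagin's method then has error terms, and that an error term can destroy all information in the finite groups $I^j/I^{j+1}$.

We shall avoid Kolyvagin derivatives altogether. The relevant Selmer complex is given by a matrix with one more column than it has rows, and one must show that a certain vector in its kernel is a multiple of the vector of maximal minors. This is automatic if the minors vanish only in codimension two. We arrange this by deforming the matrix along tamely ramified characters whose Bockstein homomorphisms span all of $\mathrm{Hom}(H^1,H^2)$. The outcome (Theorem \ref{det}) is one inclusion in the equivariant form of Kato's main conjecture over real abelian $p$-extensions, for every $p$ with $E(\Q)[p]=0$.

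Several ingredients are borrowed. The passage to a limit over auxiliary primes is that of Taylor and Wiles \cite{TW}, which was applied to Euler systems by Sweeting \cite{Sw}. Modular elements in tame towers were studied by Kriz and Nordentoft \cite{KN}. The comparison of two primes whose Frobenius elements differ by a commutator is familiar from R\'edei symbols and from the work of Smith \cite{Sm}. Our treatment of isogenous lattices follows Wuthrich \cite{Wu}, and our local points are modelled on those of Kobayashi \cite{Ko} and Otsuki \cite{Ots}. The general plan of passing from determinants to modular elements is that of \cite{BKS,BH}.

We do not prove the leading term formula. Nor do we treat the variants of the conjecture at non-trivial characters, or at primes dividing $|E(\Q)_{\rm tors}|$.

The article is arranged as follows. In \S2 we collect facts on determinants and Selmer complexes. In \S3 we construct the tame deformations, and in \S4 we apply them to Kato's elements. In \S5 we construct local points, and in \S6 we prove Theorem \ref{main}.

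\section{Preliminaries}

We fix a prime $p$ with $E(\Q)[p]=0$ and set $T:=T_pE$ and $V:=T\otimes\Q_p$. We write $P_\ell(X)$ for $1-a_\ell X+\ell X^2$ if $\ell\nmid N$, and for $1-a_\ell X$ otherwise. Frobenius elements are arithmetic, and we fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$.

\subsection{Determinants}\label{dets}
Let $R$ be a commutative noetherian local ring. We regard a matrix over $R$ as a complex of free modules in degrees $1$ and $2$. If $A$ is an $m\times(m+1)$ matrix, then we write $b(A)\in\ker(A)$ for the vector of its signed maximal minors. Up to a unit this element of $H^1$ depends only on the quasi-isomorphism class of the complex, and it commutes with base change. We shall use the following standard facts.

\begin{itemize}
\item[a)] If $A'=\left(\begin{smallmatrix}A&*\\0&D\end{smallmatrix}\right)$ with $D$ square, then $b(A')=\pm(\det(D)b(A),0)$.

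\item[b)] If the maximal minors of $A$ generate $R$, or an ideal of grade at least two, then $\ker(A)=R\,b(A)$ (Hilbert--Burch).

\item[c)] Let $R$ be reduced, with total quotient ring $Q$. For any perfect complex $C$ with $C\otimes Q\cong Q[-1]$ we let $b(C)\in H^1(C)\otimes Q$ be the image of a basis of $\det^{-1}C$. This extends the previous definition. If $D\otimes Q$ is acyclic, then we similarly obtain $\mathrm{div}(D)\in Q^\times/R^\times$, which for a square matrix is its determinant. Let $C'\to C\to D$ be an exact triangle with $C\otimes Q\cong Q[-1]$. Up to units of $R$, one has $b(C)=\mathrm{div}(D)b(C')$ if $D\otimes Q$ is acyclic, and $b(C)$ maps to $\det(B)b(D)$ if $D\otimes Q\cong Q[-1]$ and $C'$ is a square matrix $B$.

\item[d)] If $R$ is Cohen--Macaulay, then an element of its total quotient ring which is regular at every prime of height one belongs to $R$.

\item[e)] Let $B$ be a square matrix over $\Z_p[G]$, with $G$ finite abelian. If its augmentation has corank at least $j$ over $\Q_p$, then $\det(B)$ lies in the $j$-th power of the augmentation ideal. Indeed, after a change of basis over $\Z_p$ it has $j$ columns with entries in that ideal.
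\end{itemize}

\subsection{Selmer complexes}\label{selmer}
Let $K_\infty$ be a totally real abelian pro-$p$ extension of $\Q$ which is a finite extension of the cyclotomic $\Z_p$-extension $\Q_\infty$. Then $\cG:=\Gal(K_\infty/\Q)=\Delta\times\Gamma$, where $\Delta$ is finite and $\Gamma$ is the image of $1+2p\Z_p$ in the inertia group at $p$. The ring $\Lambda:=\Z_p[[\cG]]$ is local and Cohen--Macaulay. It has a unique prime $\p_0$ of height one containing $p$, and $\Lambda/\p_0=\F_p[[\Gamma]]$.

Let $S$ be a finite set of places containing $\infty$, the divisors of $Np$ and the primes ramified in $K_\infty$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$. For a $\Z_p$-flat quotient $R$ of $\Lambda$ we let $g\in G_S$ act on $T\otimes R$ as $g\otimes\bar g^{-1}$. By a \emph{Selmer complex} we mean a complex
\[ C=\fib\Big(\RG(G_S,T\otimes R)\to\bigoplus_{v\in S}D_v\Big), \]
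formed on the level of cochains from maps $\RG(\Q_v,T\otimes R)\to D_v$. We always take $D_\infty:=(\tau_{\geq2}\RG(\mathbb R,T))\otimes R$. At a finite place $v$ we allow the following choices.

\begin{itemize}
\item[(rel)] $D_v=0$.
\item[(str)] $D_v=\RG(\Q_v,T\otimes R)$.
\item[(ord)] $D_v=\RG(\Q_v,T^-\otimes R)$, if $E$ has multiplicative reduction at $v$, or if $v=p$ is ordinary. Here $T^-=T/T^+$ is the usual unramified quotient of rank one.
\item[(fin)] Suppose that $v\neq p$ and that $T\otimes R=T_0\otimes_OR$, where $O$ is the valuation ring of a finite extension of $\Q_p$ and the inertia group $I_v$ acts only on the $O$-lattice $T_0$. Then $D_v$ is the square matrix $1-\Fr_v$ on $(H^1(I_v,T_0)/{\rm tors})\otimes_OR$. We write $e_v$ for its determinant.
\end{itemize}

The element $e_v$ is a unit at $\p_0$, since $\Fr_v$ has infinite order in $\cG$. If $v$ is unramified in $K_\infty$, then $e_v=P_v(v^{-1}\sigma_v^{-1})$. We write $C_S$ for the complex with (rel) at every finite place. Adding to $S$ a prime with the condition (fin) does not change a Selmer complex.

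We set $U_v:=\fib(\RG(\Q_v,T\otimes R)\to D_v)$, so that there is an exact triangle
\begin{equation}\label{tri}
\RG_c(G_S,T\otimes R)\to C\to\bigoplus_{v\in S}U_v .
\end{equation}
It shows that $C$ is perfect. Modulo the maximal ideal of $R$, each $D_v$ has cohomology in degrees $\geq0$ and each $U_v$ in degrees $\leq2$, whilst $H^0(G_S,E[p])$ and $H^3_c(G_S,E[p])$ vanish because $E(\Q)[p]=0$. Hence \emph{every Selmer complex is represented by a matrix}. By the Euler characteristic formula, this matrix has size $m\times(m+1)$ if only (rel) and (fin) occur, and then $H^1(C)=H^1(G_S,T\otimes R)$.

\begin{lem}\label{FW}
Suppose that $E[p]$ is not absolutely irreducible, and take $R=\Lambda$.
\begin{itemize}
\item[(i)] One has $H^2(C_S)_{\p_0}=0$.
\item[(ii)] If $p$ is odd and $\phi$ is an even constituent of $E[p]$, then $H^1(G_S,\phi\otimes\Lambda)_{\p_0}=0$.
\end{itemize}
\end{lem}

\begin{proof}
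The field $\Q(E[p],\sqrt{-1})$ is a Galois $p$-extension of an imaginary abelian field, and so its cyclotomic $\mu$-invariant vanishes \cite{FW,Iw}. Hence, for any subquotient $W$ of $E[p]$, only finitely many classes in $H^1(G_S(\Q_\infty),W)$ are trivial at all finite places above $S$. The local $H^2$ groups at these places are finite. Poitou--Tate duality therefore shows that $H^2(C_S\otimes\F_p[[\Gamma]])$ is finite, which gives claim (i). In the same way $H^2(G_S,\phi\otimes\F_p[[\Gamma]])$ is finite. As $\phi$ is even, the corresponding $H^1$ is also finite, and claim (ii) follows by d\'evissage.
\end{proof}

\section{Bockstein homomorphisms in tame directions}

In this section $(R_0,C)$ denotes one of the following pairs.
\begin{itemize}
\item[(I)] $R_0=\Lambda$ and $C=C_S$.
\item[(II)] $R_0=\Z_p[\chi][[\Gamma]]$ for a character $\chi$ of $\Delta$, and $C$ has the condition (rel) at $p$ and (fin) at all other finite places.
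\end{itemize}

\subsection{Towers}
Let $Q$ be a finite set of primes outside $S$, and let $\xi:G_\Q\to(\Z/p^n)^d$ be an even surjection unramified outside $Q$. Adjoining the field cut out by $\xi$ to $K_\infty$, and imposing (rel) at the primes of $Q$, we obtain a Selmer complex $C_{\xi,Q}$ over $R_0[(\Z/p^n)^d]$.

By an \emph{Euler system} we mean a family of classes $z_{\xi,Q}\in H^1(C_{\xi,Q})$ which is compatible with passing to quotients of $\xi$ and satisfies $z_{\xi,Q\cup\{q\}}=e_qz_{\xi,Q}$. We fix such a family.

We set $R:=R_0[[\Z_p^d]]=R_0[[X_1,\dots,X_d]]$, with maximal ideal $\mathfrak m$, and note that $R/\mathfrak m^n$ is a quotient of $R_0[(\Z/p^n)^d]$.

\begin{defn}
A \emph{tower of rank $d$} is a sequence $(\xi_n,Q_n)_{n\geq1}$ as above, with $|Q_n|$ bounded, together with matrices $A_n$ of a fixed size which represent the complexes $C_n:=C_{\xi_n,Q_n}$. We require that there exist a matrix $A$ and a vector $z$ over $R$ with $A_n\equiv A$ and $z_{\xi_n,Q_n}\equiv z$ modulo $\mathfrak m^n$. We call $(A,z)$ the \emph{limit} of the tower. It satisfies $Az=0$.
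\end{defn}

A subsequence of a tower gives a tower with the same limit, after reducing its $n$-th character modulo $p^n$. The complex $C$ itself defines a constant tower of rank $0$, whose limit we denote by $(A_0,z_0)$.

\begin{lem}\label{enlarge}
Suppose given a tower and, for each $n$, an even surjection $\psi_n:G_\Q\to(\Z/p^n)^t$ which is unramified outside a set $Q_n'$ of bounded size disjoint from $S\cup Q_n$. Then a subsequence of $((\xi_n,\psi_n),Q_n\cup Q'_n)$ is a tower whose limit $(A',z')$ over $R':=R[[Y_1,\dots,Y_t]]$ satisfies
\[ A'\equiv\begin{pmatrix}A&*\\0&D\end{pmatrix},\qquad z'\equiv(\det(D)z,0)\pmod{Y_1,\dots,Y_t}, \]
where $\det(D)=\lim_n\prod_{q\in Q_n'}e_q$.
\end{lem}

\begin{proof}
Modulo the $Y_k$, the $n$-th new complex is an extension of $\bigoplus_{q\in Q'_n}D_q$ by $C_n$, with $D_q$ as in (fin). It is therefore represented by a block triangular matrix, and the Euler system relation gives the corresponding formula for the class. Over a local ring, two bounded free representatives of a perfect complex are isomorphic after adding trivial summands, and isomorphisms of free modules lift. So the new complex is represented by a lift of this block matrix. These lifts have bounded size, and we conclude by compactness.
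\end{proof}

\subsection{The basic deformation}
Fix a tower with limit $(A,z)$. Let $x:R\to\cO$ be a local homomorphism to the valuation ring of a local field $L$, of any characteristic, with uniformizer $\pi$. We set $\q:=\ker(x)$, $\cO_n:=\cO/\pi^n$ and $W:=T\otimes\cO$. The module $W_n:=W/\pi^n$ is a quotient of $T\otimes R_0[(\Z/p^n)^d]$ and so carries a Galois action. We set $W_n^*:=\mathrm{Hom}_\cO(W_n,\cO_n(1))$.

\begin{prop}\label{key}
Assume the following conditions.
\begin{itemize}
\item[(H$_1$)] $T\otimes L$ is an absolutely irreducible representation of $G_\Q$.
\item[(H$_2$)] There are distinct elements $u,u^*$ of $\cO\setminus\{1\}$ and, for each $n$, an element $g_n\in G_\Q$ which acts on $W_n$ as $u$ and on $W_n^*$ as $u^*$.
\item[(H$_3$)] There is $\sigma\in\mathrm{Aut}(W)$ with $\det(\sigma-1)\neq0$ and, for each $n$, an element $\sigma_n\in G_{\Q(\mu_{2p^n})}$ which acts on $W_n$ as $\sigma$.
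\item[(H$_4$)] A fixed power of $\pi$ annihilates $H^2(U_v\otimes^{\mathbb L}\cO_n)$ for all $n$ and all $v\in S\cup Q_n$.
\end{itemize}
Then $z\in R_\q\,b(A)$.
\end{prop}

\begin{proof}
Let $a_0,\dots,a_\rho$ be a basis of the kernel of $x(A)$, and let $c_1,\dots,c_\rho$ be a basis of the row vectors $c$ with $c\,x(A)=0$. If $\rho=0$, then \S\ref{dets} b) applies, and so we assume that $\rho>0$.

\smallskip
\emph{Step 1: limit cocycles.} The vector $a_i$ defines a class in $H^1(C_n\otimes\cO_n)$, and hence a cocycle $a_{i,n}:G_{S\cup Q_n}\to W_n$. The vector $c_j$ defines a linear form on $H^2(C_n\otimes\cO_n)$. Its restriction to $H^2_c(G_{S\cup Q_n},W_n)$ corresponds, by Poitou--Tate duality, to the class of a cocycle $c_{j,n}:G_{S\cup Q_n}\to W_n^*$.

We fix a non-principal ultrafilter and take limits along it. The abstract group $\mathbb G:=\prod_nG_\Q$ then acts on $W$ and on its twisted dual $W^*$, and the above cocycles converge to cocycles $\tilde a_i:\mathbb G\to W$ and $\tilde c_j:\mathbb G\to W^*$. We claim that the classes of the $\tilde a_i$ are linearly independent over $L$, and likewise those of the $\tilde c_j$.

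Suppose that an $\cO$-linear combination $a$ of the $a_i$ gives a coboundary on $\mathbb G$. Then, for each $k$ and almost all $n$, the image of $a$ in $H^1(G_{S\cup Q_n},W_n/\pi^k)$ vanishes. Now $H^1(C_n\otimes\cO_k)$ injects into this group, since $H^0(D_v\otimes^{\mathbb L}\cO_k)=0$ for all $v$. Hence $a\equiv0$ modulo every $\pi^k$, and $a=0$.

If a combination $c$ of the $c_j$ gives a coboundary, then in the same way the form $c$ on $H^2(C_n\otimes\cO_k)$ vanishes on the image of $H^2_c$. By \eqref{tri} and (H$_4$) it is annihilated by a power of $\pi$ which is independent of $k$, and so $c=0$. This proves the claim.

\smallskip
\emph{Step 2: commutators.} Let $N_n$ be the subgroup of $G_\Q$ which acts trivially on $W_n$ and $\mu_{2p^n}$, and put $\mathbb N:=\prod_nN_n$. The element $(g_n)$ is central in $\mathbb G/\mathbb N$, and so $H^1(\mathbb G/\mathbb N,-)$ vanishes on both $W_L$ and $W^*_L$. Thus the $\tilde a_i$, and also the $\tilde c_j$, remain linearly independent on $\mathbb N$.

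By (H$_1$) and (H$_2$), the $\mathbb G$-modules $W_L$ and $W_L^*$ are absolutely irreducible and not isomorphic. It follows that the vectors $((\tilde a_i(g))_i,(\tilde c_j(g))_j)$ with $g\in\mathbb N$, whose span is $\mathbb G$-stable, span all of $W_L^{\rho+1}\oplus(W_L^*)^\rho$. By bilinearity, the matrices
\begin{equation}\label{comm}
\big(\langle\tilde a_i(h),\tilde c_j(g)\rangle-\langle\tilde a_i(g),\tilde c_j(h)\rangle\big)_{j,i}\qquad(g,h\in\mathbb N)
\end{equation}
therefore span the space of all $\rho\times(\rho+1)$ matrices over $L$. (Here and below we fix a generator of $\Z_p(1)$.) We choose pairs $(g^{(k)},h^{(k)})$, for $1\leq k\leq t$, which give a basis of this space, and we write $\tau^{(k)}=(\tau_n^{(k)})_n$ for their commutators.

After multiplying each $a_i$ by $\det(\sigma-1)$ and altering $a_{i,n}$ by a coboundary, we may assume that $a_{i,n}(\sigma_n)=0$.

At each $v\in S\cup Q_n$ the class of $a_{i,n}$ comes from $H^1(U_v\otimes^{\mathbb L}\cO_n)$. Its image under the composite $H^1(\Q_v,W_n)\to H^2_c\to H^2(C_n\otimes\cO_n)$ is therefore zero, and so $a_{i,n}\cup c_{j,n}$ is locally trivial. The group $H^2(G_{S\cup Q_n},\cO_n(1))$ injects into the sum of the local groups. We can thus choose cochains $\eta_{ij,n}$ with $d\eta_{ij,n}=a_{i,n}\cup c_{j,n}$.

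On $G_{\Q(\mu_{2p^n})}$ this equation reads $\eta(gh)=\eta(g)+\eta(h)-\langle a(g),g\,c(h)\rangle$. It implies that
\begin{equation}\label{eta}
\eta_{ij,n}(\sigma_n\tau_n^{(k)})-\eta_{ij,n}(\sigma_n)=\eta_{ij,n}(\tau_n^{(k)}),
\end{equation}
and that the right hand side converges to the $(j,i)$ entry of \eqref{comm} for the pair $(g^{(k)},h^{(k)})$.

\smallskip
\emph{Step 3: the auxiliary characters.} Choose a finite Galois extension $F_n$ of $\Q$ through which $W_n$ and all of the above cochains factor, and which contains $\mu_{2p^n}$ and the $p^n$-th roots of all primes in $S\cup Q_n$. For each $k$ choose primes of $F_n$ with Frobenius elements $\sigma_n$ and $\sigma_n\tau_n^{(k)}$. We take these to lie above $2t$ distinct rational primes $q_k,q_k'$ outside $S\cup Q_n$, which form the set $Q'_n$.

The $p^n$-th power residue symbols at the two chosen primes are even Dirichlet characters with values in $\Z/p^n$. Let $\psi_n^{(k)}$ be their difference. Since $\tau_n^{(k)}$ is a commutator in $G_{\Q(\mu_{2p^n})}$, it fixes the $p^n$-th roots of all rational numbers. Hence $\psi_n^{(k)}$ is trivial on the decomposition group of every place in $S\cup Q_n$.

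We apply Lemma \ref{enlarge} to $\psi_n=(\psi_n^{(k)})_k$, passing to a subsequence along which \eqref{eta} converges to the limit found above. By (H$_3$) one has $x(\det D)=\det(\sigma-1)^{2t}\neq0$.

\smallskip
\emph{Step 4: the Bockstein homomorphisms.} We extend $x$ to $R'$ by setting $x(Y_k)=0$. Since $x(D)$ is invertible over $L$, the kernel and cokernel of $x(A')$ over $L$ identify with those of $x(A)$. Let $\beta_k$ be the map from this kernel to this cokernel that is induced by $x(\partial A'/\partial Y_k)$.

Modulo $\pi^n$, this derivative induces the connecting homomorphism for the coefficient ring $\cO_n[Y_k]/(Y_k^2)$. Up to sign, that homomorphism is cup product with $\psi:=\psi_n^{(k)}$; this is the usual description of a Bockstein homomorphism (cf.\ \cite[\S11]{Ne} and \cite[\S3.1--3.2]{BV}).

Now the cocycle $\psi\cup a_{i,n}$ vanishes on the decomposition group of every place in $S':=S\cup Q_n\cup Q_n'$. Indeed, $\psi$ vanishes at the places of $S\cup Q_n$, and $a_{i,n}$ vanishes at those of $Q_n'$. The local complexes $D_v$ are not deformed, again because $\psi$ is trivial at $S\cup Q_n$. Thus the image of $a_i$ under the connecting homomorphism comes from the class of $\pm(\psi\cup a_{i,n},0)$ in $H^2_c(G_{S'},W_n)$.

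Since $\psi\cup a_{i,n}\cup c_{j,n}=-d(\psi\cup\eta_{ij,n})$, the value of $c_j$ on this class is
\[ \pm\sum_{v\in S'}\mathrm{inv}_v(\psi\cup\eta_{ij,n}). \]
At each prime of $Q_n'$ the cochain $\eta_{ij,n}$ is an unramified cocycle, and so only $q_k$ and $q'_k$ contribute. By the formula for the tame symbol, the sum is equal to \eqref{eta}, up to a sign which depends only on conventions. On passing to the limit, we find that the matrices of $\beta_1,\dots,\beta_t$ form a basis of the space of $\rho\times(\rho+1)$ matrices.

\smallskip
\emph{Step 5: conclusion.} Put $\q':=(\q,Y_1,\dots,Y_t)$. Over $R'_{\q'}$ the matrix $A'$ is equivalent to the direct sum of an identity matrix and a $\rho\times(\rho+1)$ matrix $A''$ with entries in $\q'$. By Step 4, these entries form a regular system of parameters of the regular local ring $R'_{\q'}/\q R'_{\q'}$. The maximal minors of $A''$ therefore generate an ideal of height two in this ring.

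As $R'_{\q'}$ is Cohen--Macaulay and flat over $R_\q$, they also generate an ideal of grade at least two in $R'_{\q'}$. By \S\ref{dets} b) one has $z'\in R'_{\q'}b(A')$. We now set $Y_k=0$, use \S\ref{dets} a), and cancel the unit $\det(D)$ of $R_\q$.
\end{proof}

\subsection{Divisibility of Euler systems}

\begin{thm}\label{ES}
In case (I) one has $z_0\in\Lambda_{\p_0}b(A_0)$, and in case (II) one has $z_0\in R_0[1/p]\,b(A_0)$.
\end{thm}

\begin{proof}
We first consider case (I). If $E[p]$ is not absolutely irreducible, then the claim follows from Lemma \ref{FW}(i) and \S\ref{dets} b).

Otherwise we apply Proposition \ref{key} to the constant tower and to $x:\Lambda\to\F_p[[\Gamma]]$. For (H$_2$) we take an element of $G_{\Q(E[p])}$ which acts non-trivially on $\Q_\infty$. The image of $G_{\Q(\mu_{p^\infty})}$ in $\mathrm{SL}_2(\F_p)$ is not a $p$-group: if it were, then it would be trivial by irreducibility, and $G_\Q$ would act on $E[p]$ through an abelian group. It thus contains an element without the eigenvalue $1$, which gives (H$_3$). Finally, (H$_4$) holds at $\infty$ because $U_\infty$ lies in degrees $\leq1$, and at the finite places because none of them splits completely in $\Q_\infty$.

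In case (II) we begin by constructing a tower of rank two. The image of $G_{\Q(\mu_{p^\infty})}$ is open in $\mathrm{SL}(T)$ or, if $E$ has complex multiplication, contains an open subgroup of a torus of $\mathrm{SL}(V)$. We can therefore choose $\sigma\in G_{\Q(\mu_{p^\infty})}$ whose eigenvalues on $V$ are not roots of unity. This being an open condition, we may also assume that $\sigma$ moves some $p$-power root of $p$.

For each $n$ we take two primes $q_1,q_2\notin S$ whose Frobenius elements agree with $\sigma$ on $E[p^n]$, $\mu_{2p^n}$ and $p^{1/p^n}$, and in $\cG/\Gamma^{p^n}$. Applying Lemma \ref{enlarge} to their power residue symbols, we obtain a tower with limit $(A,z)$ over $R=R_0[[X_1,X_2]]$. By the choice of $\sigma$, the element $\det(D)\in R_0$ is non-zero, and the Frobenius elements at $p$ converge to a non-zero element of $\Z_p^2$.

We claim that (H$_1$)--(H$_4$) hold at all closed points $x$ of $\mathrm{Spec}\,R[1/p]$ outside a closed subset of codimension two.

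Condition (H$_1$) always holds. If $x(1+X_i)\neq\pm1$ for some $i$, then an inertia element at $q_i$ gives both (H$_2$) and (H$_3$). At a place $\ell$ with the condition (fin), the group in (H$_4$) is a quotient of $H^1(I_\ell,T_0)_{\rm tors}\otimes\cO_n$. At a place $v$ with the condition (rel), it is the module of coinvariants of $W_n(-1)$ under the decomposition group, and so is annihilated by $\det(1-g\mid W_n(-1))$ for every $g$ in that group.

For $v=p$ we take $g$ to be, first, an inertia element which generates $\Gamma$ and, second, a Frobenius element with trivial image in $\Gamma$. In the limit this gives non-zero elements of $\Z_p[\chi][[\Gamma]]$ and of $\Z_p[\chi][[X_1,X_2]]$ respectively. For $v=q_i$ we obtain, after passing to a subsequence, the element $X_i^2$ (up to a unit) and an Euler factor which is non-zero modulo $(X_1,X_2)$. In each case the two elements are coprime in $R[1/p]$, and the claim follows.

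Since $R[1/p]$ is a Jacobson ring, each of its primes $\mathfrak P$ of height one is contained in a maximal ideal at which Proposition \ref{key} applies. Thus $z\in R_{\mathfrak P}b(A)$ for all such $\mathfrak P$, and hence $z\in R[1/p]b(A)$. We now set $X_1=X_2=0$ and cancel $\det(D)$.
\end{proof}

\section{Zeta elements}

\subsection{Kato's theorems}
We identify $V$ with $H^1(E_{\overline\Q},\Q_p)(1)$, and use $\omega$ to regard the dual exponential map over a number field $F$ as taking values in $F_p:=F\otimes\Q_p$. Let $z$ be a norm-compatible family of classes over an abelian extension of $\Q$, and let $\chi$ be a character which factors through a finite layer $F$. We define the \emph{value} of $z$ at $\chi$ to be
\[ z[\chi]:=\sum_{\sigma\in\Gal(F/\Q)}\chi(\sigma)\,\sigma(\exp^*z_F)\in\overline\Q_p . \]
We write $L_S(E,\chi,s)$ for the twisted $L$-series without its Euler factors at $S$, and $\gamma^\pm$ for generators of $H_1(E(\mathbb C),\Z)^\pm$. We shall use the following results of Kato \cite{Ka}.

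\begin{itemize}
\item[(K$_1$)] (Theorems 12.4(2) and 12.5(1).) Let $\chi_0$ be a Dirichlet character of conductor prime to $p$, and let $f_{\chi_0}$ be the newform attached to the twist of $f$ by $\chi_0$. The rational Iwasawa cohomology over $\Q(\mu_{p^\infty})$ of the corresponding twist of $V$ is free of rank one. It contains a class whose value at $\chi_0\chi_1$, for each $\chi_1$ of $p$-power conductor, is $L_{\{p\}}(f_{\chi_0},\chi_1,1)$ times a non-zero constant which depends only on $\chi_0$ and $\chi_1(-1)$.

\item[(K$_2$)] (Theorems 6.6, 9.7 and 13.6 and Proposition 8.12, for the elements indexed by $\mathrm{SL}_2(\Z)$.) There is a Galois stable lattice $T_\bullet\subset V$ with the following property. Let $m$ be a product of primes of $S$, and let $c,d>1$ be congruent to $1$ modulo $6N$ and prime to $S$. For each $\delta\in T_\bullet(-1)\subset H^1(E(\mathbb C),\Q_p)$ there is a class in the Iwasawa cohomology of $T_\bullet$ over $\Q(\mu_{mp^\infty})$ whose value at $\chi$ is
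\[ (c^2-c\bar\chi(c))(d^2-d\bar\chi(d))\,\frac{\delta(\gamma^\pm)}{\int_{\gamma^\pm}\omega}\,L_S(E,\chi,1),\qquad\pm=\chi(-1). \]
\end{itemize}

By Rohrlich's theorem \cite{Ro}, almost all of the values in (K$_1$) are non-zero. In particular, a rational Iwasawa cohomology class is determined by its values.

\subsection{Integrality}

\begin{prop}\label{zeta}
For $K_\infty$ and $S$ as in \S\ref{selmer} there is a unique $z_S\in H^1(C_S)$ with $z_S[\chi]=L_S(E,\chi,1)/\Omega$ for all characters $\chi$ of $\cG$ of finite order. For each character $\chi$ of $\Delta$, its image over $\Z_p[\chi][[\Gamma]][1/p]$ is divisible by $\prod_{\ell\in S\setminus\{p,\infty\}}e_\ell$.
\end{prop}

\begin{proof}
Let $z_\delta$ be the corestriction to $K_\infty$ of the class in (K$_2$), and put $\nu:=(c^2-c\sigma_c)(d^2-d\sigma_d)$. This is a unit of $\Lambda_{\p_0}$. Choose $\delta_0\in H^1(E(\mathbb C),\Z)$ with $\delta_0(\gamma^+)=1$. We may assume that $\Omega=c_\infty\int_{\gamma^+}\omega$, where $c_\infty$ is the number of components of $E(\mathbb R)$. Extending $\delta\mapsto z_\delta$ by linearity, we set
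\[ z_S:=(c_\infty\nu)^{-1}z_{\delta_0}. \]
This is a vector over the total quotient ring of $\Lambda$, and it lies in the kernel of a matrix which represents $C_S$.

The elements $e_\ell$ interpolate the Euler factors of the twisted newforms. A comparison of values thus shows that, on each component of $\Lambda[1/p]$, the vector $z_S$ is a constant multiple of $\prod e_\ell$ times the class in (K$_1$). This proves the last assertion, and shows that $z_S$ has coordinates in $\Lambda[1/p]$ and has the stated values. By \S\ref{dets} d), it remains to prove that its coordinates lie in $\Lambda_{\p_0}$.

Call a stable lattice $T'$ \emph{good} if $z_\delta\in H^1(G_S,T'\otimes\Lambda)_{\p_0}$ for all $\delta\in T'(-1)$. All scalar multiples of $T_\bullet$ are good, and so $T$ is good if $E[p]$ is irreducible.

If $E[p]$ is reducible, then $p$ is odd. Let $T'$ be good, and let $T''\subset T'$ be a stable sublattice of index $p$, with quotient $\phi$. If $\phi$ is even, then the two localized cohomology groups coincide by Lemma \ref{FW}(ii). If $\phi$ is odd, then $T''(-1)^+=pT'(-1)^+$, and $z_\delta$ depends only on the plus part of $\delta$. In both cases $T''$ is good. Since $T$ is reached from a multiple of $T_\bullet$ by such steps, it is good.

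This completes the proof unless $p=c_\infty=2$. In that case $\gamma^+$ and $\gamma^-$ form a basis of $H_1(E(\mathbb C),\Z)$, and we can arrange that $\delta_0(\gamma^-)=0$. As $T$ is a multiple of $T_\bullet$, (K$_2$) gives a class over $K_\infty(\sqrt{-1})$, with coefficients in $T$, whose values at odd characters vanish.

The curve $E$ has no point of order two over this pro-$2$ extension of $\Q$. Its Iwasawa cohomology is therefore torsion-free, and so the class is invariant under complex conjugation. By the inflation-restriction sequence it is the restriction of a class $z'\in H^1(C_S)$. Thus $z_{\delta_0}=2z'$, as required.
\end{proof}

\begin{thm}\label{det}
One has $z_S\in\Lambda\,b(C_S)$.
\end{thm}

\begin{proof}
Proposition \ref{zeta} applies to each of the fields occurring in \S3. By uniqueness, the resulting classes form an Euler system in case (I).

Now fix a character $\chi$ of $\Delta$, and divide the image of each of these classes by $\prod_{\ell\in S\setminus\{p,\infty\}}e_\ell$. The quotients are integral after inverting $p$, by Proposition \ref{zeta}. They are integral at the prime of height one above $p$, because each $e_\ell$ is a unit there. By \S\ref{dets} d) they form an Euler system in case (II). By \S\ref{dets} a), the vectors $b$ of the two cases differ by the same product of Euler factors.

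Theorem \ref{ES} therefore shows that $z_S\in\Lambda_\p b(C_S)$ for every prime $\p$ of height one. By Rohrlich's theorem $z_S$, and hence $b(C_S)$, is non-zero on every component. So $z_S=u\,b(C_S)$ for a unique $u$ in the total quotient ring, and $u\in\Lambda$ by \S\ref{dets} d).
\end{proof}

\section{Local points}

\subsection{Honda theory}
Let $\hat E$ be the formal group of $E$ over $\Z_p$, and let $\log$ be the logarithm attached to $\omega$. By \cite[Th.\ 9]{Ho}, $\hat E$ is strictly isomorphic to the formal group with logarithm $F(X)=\sum_ka_{p^k}X^{p^k}/p^k$.

Let $\mathcal W$ be a finite \'etale $\Z_p$-algebra. We extend its Frobenius $\varphi$ to power series by $X\mapsto(1+X)^p-1$, and we fix a compatible system of roots of unity $\zeta_{p^n}$.

\begin{lem}\label{honda}
If $x\in X\mathcal W[[X]]$ and $x'(0)\in P_p(\varphi)\mathcal W$, then for $n\geq1$ the sum
\[ \sum_{k<n}a_{p^k}p^{-k}(\varphi^kx)(\zeta_{p^n}-1) \]
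is the logarithm of a point of $\hat E$ over $\mathcal W[\zeta_{p^n}]$.
\end{lem}

\begin{proof}
For $h\in X\mathcal W[[X]]$ put $\partial(h):=P_p(\varphi/p)F(h)$. Since $\varphi^ih\equiv h^{p^i}$ modulo $p$, the difference $F(\varphi^ih)-F(h^{p^i})$ lies in $p\mathcal W[[X]]$. The recursion for the $a_{p^k}$ then shows that $\partial(h)\in X\mathcal W[[X]]$.

The map $\partial$ is additive for the formal group law, and $\partial(wX^i)\equiv P_p(p^{i-1}\varphi)(w)X^i$ modulo $X^{i+1}$. As $P_p(p^{i-1}\varphi)$ is bijective on $\mathcal W$ for $i\geq2$, successive approximation gives an $h$ with $\partial(h)=x$. The series $\varphi^kF(h)$ vanishes at $\zeta_{p^n}-1$ for $k\geq n$, and so the displayed sum telescopes to $F(h(\zeta_{p^n}-1))$.
\end{proof}

\subsection{The ordinary case}
Suppose now that $p\nmid a_p$, and write $P_p(X)=(1-\alpha X)(1-\beta X)$ with $\alpha\in\Z_p^\times$ and $\beta\in p\Z_p$. For $x\in\mathcal W[[X]]$ we define
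\[ l_n(x):=(1-\alpha\varphi/p)^{-1}x(0)+\sum_{k<n}(\alpha/p)^k\big(\varphi^k(x-x(0))\big)(\zeta_{p^n}-1). \]
Then
\begin{equation}\label{islog}
l_n(x)\in\log\hat E(\mathcal W[\zeta_{p^n}])\quad\text{if }x(0)\in p\mathcal W\text{ and }x'(0)\in(1-\alpha\varphi)\mathcal W.
\end{equation}
Indeed, the first term lies in $p^2\mathcal W$, and for the second one applies Lemma \ref{honda} to $(1-\beta\varphi/p)(x-x(0))$. A direct calculation also shows that, for $w\in\mathcal W$ and $n\geq1$, the elements
\[ c_n(w):=\alpha^{-n}l_n(\varphi^{-n}(w)(1+X)) \]
are compatible under the trace.

Let $m$ be prime to $p$, let $K_n$ be the maximal real $p$-extension of $\Q$ in $\Q(\mu_{mp^n})$, and take $K_\infty:=\bigcup_nK_n$. Let $\gamma\in\Gamma$ correspond to $\kappa:=1+2p$, and write $\#$ for the involution which inverts group elements. We put $j_1:=\gamma-\kappa$ and $D_p:=\RG(\Q_p,T^-\otimes\Lambda)$.

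A norm-compatible family $y$ of points of $\hat E$ over the algebras $K_{n,p}$ defines, by Kummer theory and local duality, a $\Lambda$-linear form $\langle-,y\rangle$ on $H^1(D_p)$. At each finite level it is given by $z\mapsto\sum_\sigma(z,\sigma y)\sigma$, where $(\,,)$ is the Tate pairing.

\begin{lem}\label{ord}
For each $w\in\Z[\mu_m]\otimes\Z_p$ there is such a family $y$ with
\[ \log y_n=j_1\Tr_{\Q(\mu_{mp^n})/K_n}c_n(w)\qquad\text{and}\qquad\langle b(D_p),y\rangle\in j_1^\#\Lambda . \]
\end{lem}

\begin{proof}
We adjoin an unramified variable. Let $O_i$ be the valuation ring of the unramified extension of $\Q_p$ of degree $p^i$, and choose trace-compatible elements $t_i\in O_i$ with $t_0=1$. The traces of the elements $c_n(w\otimes t_i)$ form a trace-compatible family $\mathbf c$ in the algebras $K_{n,p}\otimes O_i$. The ring $\Lambda':=\Z_p[[\cG\times\Z_p]]$ acts on such families, and $\varphi$ acts as a group element whose second component is a generator.

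Put $j_2:=p(1-\alpha\varphi)$. The elements $j_1$ and $j_2$ lie in no common prime of $\Lambda'$ of height one. The families $j_1\mathbf c$ and $j_2\mathbf c$ arise from series of the form
\[ w'((1+X)^\kappa-\kappa(1+X))\qquad\text{and}\qquad p(1-\alpha\varphi)(w')(1+X), \]
and so by \eqref{islog} they consist of logarithms of points. The fibres of $\log$ are finite, so by compactness we can choose these points to form norm-compatible families $y^{(1)}$ and $y^{(2)}$. The family $j_2y^{(1)}-j_1y^{(2)}$ consists of torsion points, and hence defines the zero linear form.

Let $D':=\RG(\Q_p,T^-\otimes\Lambda')$. The decomposition group has rank two in $\cG\times\Z_p$. Hence, at a prime of $\Lambda'$ of height one, the fibre of $D'$ has trivial $H^0$ and $H^2$. The localization of $D'$ at such a prime is thus a free module of rank one in degree $1$, generated by $b(D')$. It follows that the element
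\[ \langle b(D'),y^{(1)}\rangle/j_1^\#=\langle b(D'),y^{(2)}\rangle/j_2^\# \]
is regular at all primes of height one, and so lies in $\Lambda'$. We take for $y$ the part of $y^{(1)}$ with $i=0$, and specialize along $\Lambda'\to\Lambda$.
\end{proof}

\section{The order of vanishing}

Membership of $I^j$ can be tested over $\Z_p$ at each prime $p$ which is not invertible in $\mathcal R$; if $\mathcal R=\Q$, then any one prime with $E(\Q)[p]=0$ will do. All of these primes satisfy our standing hypothesis.

Let $K$ be the maximal real $p$-extension of $\Q$ in $\Q(\mu_M)$, and put $G:=\Gal(K/\Q)$. Then $\Z_p[G]$ is the only local factor of $\Z_p[G_M]$ in which the augmentation ideal is proper. From now on $I$ denotes the augmentation ideal of $\Z_p[G]$.

We write $\Q_p[\mu_M]$ for the group algebra of $\mu_M$, extend $\lambda$ to it linearly, and define
\[ \Theta_M(x):=\Omega^{-1}\sum_{a\in(\Z/M)^\times}\lambda(\sigma_ax)\,\sigma_a\in\Q_p[G]. \]
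We shall prove, by induction on $M$, that $\Theta_M(\zeta)\in I^{r+s(M)}$ for every $\zeta$ of order $M$.

\subsection{Reductions}\label{red}
If $\zeta$ has order $M'$ dividing $M$, then $\Theta_M(\zeta)$ is the product of any lift of $\Theta_{M'}(\zeta)$ with $\sum_{a\equiv1\,(M')}\sigma_a$. By induction, we may therefore ignore all roots of unity of order $M'<M$ with $s(M')=s(M)$.

Suppose that $\ell\neq p$ and $\ell^2\mid M$. Then $M$ and $M/\ell$ give the same field $K$. The Hecke relation expresses $\Theta_M(\zeta)$ as $a_\ell\Theta_{M/\ell}(\zeta^\ell)$ if $\ell\mid N$, and as $a_\ell\Theta_{M/\ell}(\zeta^\ell)-\Theta_{M/\ell}(\zeta^{\ell^2})$ otherwise. So we may assume that $M=mp^n$, with $m$ square-free and prime to $p$.

We write $m=m_1m_2$, where $m_2$ is the product of the split multiplicative primes dividing $m$, and put
\[ x_m:=\prod_{\ell\mid m_1}(\zeta_\ell-1)\prod_{\ell\mid m_2}\zeta_\ell\in\Q_p[\mu_M]. \]
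It now suffices to treat $\Theta_M(x_mx_p)$, where
\[ x_p:=\begin{cases}1,&\text{if }n=0,\\ \zeta_{p^n}-1,&\text{if }n>0\text{ and }p\mid a_p,\\ \zeta_{p^n}-(\beta/p)\zeta_{p^n}^p,&\text{if }n>0\text{ and }p\nmid a_p.\end{cases} \]
(Note that $\beta=0$ if $p$ is a prime of multiplicative reduction.)

We take $K_\infty$ as in \S5.2, and let $S$ consist of $\infty$ and the divisors of $MNp$. For $w\in K_p$ we set
\[ \Phi(w):=\sum_{\sigma\in G}\Tr_{K/\Q}(\exp^*(z_S)\,\sigma w)\,\sigma . \]
The value of $\Phi(w)$ at a character $\chi$ is $(\sum_\sigma\chi(\sigma)\sigma w)L_S(E,\bar\chi,1)/\Omega$.

Let $[\ell]$ be the endomorphism $\zeta\mapsto\zeta^\ell$ of $\Q_p[\mu_M]$, and let $\mathrm{tr}:\Q_p[\mu_M]\to K_p$ be evaluation in $\Q(\mu_M)_p$ followed by the trace. In the Dirichlet series defining $\lambda$, we separate each index into its part supported on $S$ and its part prime to $S$. This gives
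\[ \Theta_M(x)=\Phi\Big(\mathrm{tr}\Big(\prod_{\ell\in S\setminus\{\infty\}}P_\ell([\ell]/\ell)^{-1}x\Big)\Big). \]

For $x=x_mx_p$, the operator at a prime $\ell\neq p$ has the following effect.
\begin{itemize}
\item If $\ell\nmid M$, then it multiplies $\Phi$ by $e_\ell^{-1}$.
\item If $\ell\mid m_1$, then it acts trivially, because $[\ell](\zeta_\ell-1)=0$.
\item If $\ell\mid m_2$, then it sends $\zeta_\ell x'$, for $x'\in\Q_p[\mu_{M/\ell}]$, to $(\zeta_\ell-1)x'+(1-\sigma_\ell/\ell)^{-1}x'$. It therefore multiplies $\Phi$ by the element $\epsilon_\ell$ whose value at $\chi$ is $1$ if $\chi$ is ramified at $\ell$, and is $(1-\bar\chi(\ell))/(1-\bar\chi(\ell)/\ell)$ otherwise.
\end{itemize}

We let $\epsilon$ be the product of these elements $e_\ell^{-1}$ and $\epsilon_\ell$, and put $\Psi:=\epsilon\Phi$. Then
\begin{equation}\label{theta}
\Theta_M(x_mx_p)=\Psi(w_M),\qquad w_M:=\mathrm{tr}\big(P_p([p]/p)^{-1}x_mx_p\big).
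\end{equation}

\subsection{The modified Selmer complex}
Let $C^\natural$ be the Selmer complex over $\Lambda$ with the condition (ord) at the divisors of $m_2$, (rel) at the divisors of $m_1p$, and (fin) at the remaining primes of $S$.

Let $\ell$ divide $m_2$, and let $\tau$ generate its inertia group in $\cG$. Then $D_\ell=\RG(\Q_\ell,\Lambda)$ is the fibre of $1-\Fr_\ell$ on the complex $\tau-1:\Lambda\to\Lambda$, placed in degrees $0$ and $1$. The element $\Fr_\ell$ acts on these two terms as $\sigma_\ell^{-1}$ and $\sigma_\ell^{-1}(1+\tau+\dots+\tau^{\ell-1})^{-1}$ respectively. Since $\tau^{\ell-1}=1$, it follows that $\mathrm{div}(D_\ell)=\epsilon_\ell^{-1}$, where $\epsilon_\ell$ is defined over the total quotient ring of $\Lambda$ by the same formula as above.

By \S\ref{dets} c), one has $b(C^\natural)=\epsilon\,b(C_S)$ up to a unit. Theorem \ref{det} thus provides a class
\[ z^\natural\in\Lambda\,b(C^\natural)\quad\text{whose image in }H^1(C_S)\text{ is }\epsilon z_S . \]

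We use the subscripts $K$ and $\mathbf 1$ for base change to $\Z_p[G]$ and, along the augmentation, to $\Q_p$. Since $H^1(\Q_\ell,V)=0$ for $\ell\neq p$, there is an exact sequence
\[ 0\to\bigoplus_{\ell\mid m_2}H^0(\Q_\ell,\Q_p)\to H^1(C^\natural_{\mathbf 1})\to H^1(G_S,V)\to0 . \]
We write $\mathcal E$ for the inverse image of $E(\Q)\otimes\Q_p$. It has dimension $r+s(m)$.

A point $y$ in the $p$-completion of $E(K_p)$ defines, by local duality, a morphism $C^\natural_K\to\Z_p[G][-1]$. Its fibre $C^y$ is represented by a square matrix $B_y$, obtained by adding one row to a matrix for $C_K^\natural$. This row takes the value $\pm\det(B_y)$ on $b(C^\natural_K)$, and the value $\pm\Psi(\log y)$ on $z^\natural$. Moreover, its augmentation vanishes on $\mathcal E$, because local points are orthogonal to one another. By \S\ref{dets} e) we obtain
\begin{equation}\label{point}
\Psi(\log y)\in\det(B_y)\Z_p[G]\subset I^{r+s(m)} .
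\end{equation}

\subsection{The proof of Theorem \ref{main}}
We consider the three cases of \S\ref{red} in turn.

\smallskip
\emph{The case $n>0$ and $p\mid a_p$.} Here $s(M)=s(m)$, and $P_p(\varphi)$ is bijective on $\Z[\mu_m]\otimes\Z_p$. Lemma \ref{honda}, applied to the series $x_mX$, shows that $w_M$ is the logarithm of a point. The claim follows from \eqref{theta} and \eqref{point}.

\smallskip
\emph{The case $n=0$.} Now $p$ is unramified in $K$, and so $\cO_K\otimes\Z_p$ has a $\Z_p[G]$-generator $w$. The element $w_M$ is a $\Z_p[G]$-multiple of $P_p(\sigma_p/p)^{-1}w$. Let $y$ be the point of $Y:=\hat E(p^2\cO_K\otimes\Z_p)$ with logarithm $p^2w$, so that $Y=\Z_p[G]y$. We must show that
\[ \Psi(\log y)/\big(p^2P_p(\sigma_p^{-1}/p)\big)\in I^{r+s(m)} . \]

Let $U$ be the $p$-completion of the group of points of $E(K_p)$ with non-singular reduction. Then $U/Y$ is an extension of the $p$-part of the group of non-singular points over $\cO_K/p$ by $\F_p[G]$. The former module is $\Z_p[G]/(\sigma_p-\alpha)$ in the good ordinary case, $\F_p[G]$ in the additive case, and zero otherwise. In each case it is isomorphic to $\Z_p[G]/(pP_p(\sigma_p/p))$. Hence the Pontryagin dual $(U/Y)^\vee$ has projective dimension one, and its Fitting ideal is generated by $p^2P_p(\sigma_p^{-1}/p)$.

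Let $D^y$ be the fibre of the morphism $\RG(K_p,T)\to\Z_p[G][-1]$ defined by $y$. Local duality identifies $H^2(D^y)$ with the Pontryagin dual of $(H^1(K_p,T)/Y)_{\rm tors}$, and so $H^2(D^y)$ surjects onto $(U/Y)^\vee$. The fibre of $C^y\to D^y$ is a Selmer complex with the condition (str) at $p$, and so it has no $H^3$. Thus $H^2(C^y)=\mathrm{cok}(B_y)$ also surjects onto $(U/Y)^\vee$.

The kernel of the resulting map from the target of $B_y$ to $(U/Y)^\vee$ is free. We can therefore write $B_y=B_1B_2$, with $B_1$ a square presentation matrix of $(U/Y)^\vee$. The augmentation of $B_1$ is invertible over $\Q_p$, and so that of $B_2$ has corank at least $r+s(m)$. By \eqref{point} the displayed quotient is a multiple of $\det(B_2)$, and we conclude by \S\ref{dets} e).

\smallskip
\emph{The case $n>0$ and $p\nmid a_p$.} Here $w_M=\mathrm{tr}((1-\alpha[p]/p)^{-1}x_m\zeta_{p^n})$ is the trace of $c_n(w)$, for $w:=\alpha^n\varphi^n(x_m)$. Let $y$ be the family given by Lemma \ref{ord}.

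The fibre of $C^\natural\to D_p$ is a Selmer complex of Euler characteristic zero, and so it is represented by a square matrix $B$ over $\Lambda$. By \S\ref{dets} c) and Lemma \ref{ord},
\[ \langle z^\natural,y\rangle\in\det(B)\langle b(D_p),y\rangle\Lambda\subset j_1^\#\det(B)\Lambda . \]
The image of the left hand side in $\Z_p[G]$ is $\pm\Psi(j_1w_M)=\pm j_1^\#\Psi(w_M)$, and $j_1^\#$ is a non-zero-divisor in $\Z_p[G]$. Hence $\Psi(w_M)\in\det(B_K)\Z_p[G]$.

Finally, the kernel of $B_{\mathbf 1}$ is an extension of $\ker(H^1(C^\natural_{\mathbf 1})\to H^1(\Q_p,T^-\otimes\Q_p))$ by $H^0(\Q_p,T^-\otimes\Q_p)$. The first of these spaces contains $\mathcal E$, because $\hat E(p\Z_p)$ has finite index in $E(\Q_p)$. The second has dimension one if $E$ has split multiplicative reduction at $p$. So $B_{\mathbf 1}$ has corank at least $r+s(M)$, and $\det(B_K)\in I^{r+s(M)}$ by \S\ref{dets} e). This completes the proof of Theorem \ref{main}. \qed

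\end{document}
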